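\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Sbar}{\overline{\mathcal{S}}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[Subgroups of fibers and curves with a torsion value]{Unlikely Intersections between Subgroups of Fibers and Curves with a Torsion Value}
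\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an abelian scheme over a smooth curve and a curve inside it that generates the generic fiber, all defined over the algebraic numbers. Pink conjectured that only finitely many points of this curve lie in an algebraic subgroup of codimension at least two of their fiber. We prove this for every abelian scheme, with no restriction on the fibers or the subgroups, as soon as the curve passes through one torsion point, which may lie at infinity. In particular, the conjecture holds for all sections of an abelian scheme that has a place of purely additive reduction. The main step is a height bound that is logarithmic in the degree. It covers fibers with extra endomorphisms and uses neither $G$-functions nor multiplicative degeneration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

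Let $K\subset\mathbb{C}$ be a number field, let $\cS$ be a smooth and geometrically irreducible curve over $K$ with smooth completion $\Sbar$, and let $\pi:\cA\to\cS$ be an abelian scheme of relative dimension $g$. Points, subgroups and homomorphisms are taken over $\Qbar\subset\mathbb{C}$ unless we say otherwise. We write $\cA_s$ for the fiber over $s$ and $\xi$ for a geometric generic point of $\cS$. For $j\geq0$ we put
\[
\cA^{[j]}=\bigcup_{s\in\cS}\ \bigcup_{\substack{H\subset\cA_s\text{ algebraic subgroup}\\ \codim H\geq j}}H .
\]
A point of an abelian variety \emph{generates} it if it lies in no proper algebraic subgroup. An irreducible closed curve $\cC\subset\cA$ with $\pi(\cC)=\cS$ is called \emph{generating} if the points of $\cC_\xi$ generate $\cA_\xi$. This article is about the following case of Conjecture 6.1 in \cite{Pink}. It is a consequence of the Zilber-Pink conjecture for the universal abelian variety.

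\begin{conj}[Pink]\label{conj:pink}
If $\cC$ is generating, then $\cC\cap\cA^{[2]}$ is finite.
\end{conj}

Habegger and Pila \cite{HP} proved the conjecture for constant $\cA$. Their theorem has recently been extended to subvarieties of any dimension \cite{OAI1}. For general $\cA$, Masser and Zannier \cite{MZ} treated the torsion points, and Barroero and Capuano \cite{BC20} treated all subgroups that come from the generic fiber. See \cite{Ge} and \cite{BCGT} for such subgroups and higher-dimensional subvarieties.

The remaining subgroups lie in fibers with extra endomorphisms. For a general abelian scheme they have been handled only over particular sets of fibers. Dill \cite{Dill} dealt with the fibers in one isogeny class, where he also allowed translation by a group of finite rank. (The conjecture on isogeny orbits that motivated his work is now a theorem of Richard \cite{Ric} over $\Qbar$.) Ferrigno \cite{Fer} dealt with the fibers that have complex multiplication. This extended a result of Barroero \cite{Bar} which, together with \cite{BC16}, settles Conjecture \ref{conj:pink} for fibered powers of an elliptic scheme.

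In these two situations, the height of the fiber is known in advance to be small compared with its degree. For an arbitrary fiber with extra endomorphisms no such bound is known, and this is the obstacle to Conjecture \ref{conj:pink}. We overcome it for curves that pass through a torsion point. A weaker condition will be enough.

The \emph{constant part} of $\cA_\xi$ is its largest abelian subvariety that is a quotient of an abelian variety defined over $\Qbar$. A point is \emph{constant} if it is the image of a $\Qbar$-point under a homomorphism from such an abelian variety. Choose a finite cover of $\cC$ by a smooth curve over which the constant part is defined and $\cA$ has semistable reduction. Over this cover, $\cC$ determines a section $\sigma'$ of the quotient $\cA'$ of $\cA$ by its constant part.

\begin{defn}\label{defn:torsionvalue}
The curve $\cC$ \emph{has a torsion value} if some positive multiple of $\sigma'$ meets the zero section in the N\'eron model of $\cA'$ over the smooth completion of the cover.
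\end{defn}

This does not depend on the cover. It holds whenever $\cC$ contains a torsion point of some fiber, and it holds trivially if $\cA$ is isotrivial. Here are our main results.

\begin{thm}\label{thm:main}
If $\cC$ is generating and has a torsion value, then $\cC\cap\cA^{[2]}$ is finite.
\end{thm}

\begin{thm}\label{thm:height}
Suppose that the constant part of $\cA_\xi$ is zero and that $\cC$ is generating and has a torsion value. Let $h_{\Sbar}$ be a Weil height on $\Sbar$. Then there is a constant $c$ such that
\[ h_{\Sbar}(\pi(p))\leq c\log\bigl(2[K(p):K]\bigr)\qquad\text{for all }p\in\cC\cap\cA^{[1]}.\]
\end{thm}

Theorem \ref{thm:main} makes no assumption on the dimension, the monodromy or the isogeny factors of $\cA$, and the base may be complete. For many abelian schemes, every section has a torsion value.

\begin{cor}\label{cor:additive}
Suppose that the N\'eron model of $\cA$ over $\Sbar$ has a fiber whose identity component is unipotent. Then Conjecture \ref{conj:pink} holds for the image of every section of every fibered power of $\cA$.

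In particular, let $P_1,\dots,P_r$ be sections of $\cA$ that are linearly independent over $\End(\cA_\xi)$. Then $P_1(s),\dots,P_r(s)$ are linearly independent over $\End(\cA_s)$ for all but finitely many of the $s\in\cS$ for which $\cA_s$ contains no elliptic curve.
\end{cor}

The hypothesis is satisfied by the twist of an arbitrary abelian scheme by a double cover that ramifies over a point of $\cS$. It is also satisfied at $t=\infty$ by the Jacobians of the curves $y^2=f(x)+t$, where $f$ is any polynomial of degree at least $3$.

We can also translate by the orbit of a group of finite rank, as in Theorem 1.2 of \cite{Dill}, but now over all fibers and under all homomorphisms.

\begin{cor}\label{cor:orbit}
Let $A_0$ be an abelian variety over $\Qbar$ and let $\Gamma\subset A_0$ be a subgroup of finite rank. For $s\in\cS$, let $\Gamma_s$ be the sum of the groups $\phi(\Gamma)$ with $\phi\in\Hom(A_0,\cA_s)$. Suppose that $\cC$ has a torsion value and that no point of $\cC_\xi$ lies in a translate of a proper algebraic subgroup by a constant point. Then only finitely many points of $\cC$ lie in $\Gamma_s+H$ for some $s\in\cS$ and some algebraic subgroup $H\subset\cA_s$ of codimension at least $2$.
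\end{cor}

We have not been able to remove the hypothesis on torsion values, so Conjecture \ref{conj:pink} remains open in general. The hypothesis is a real restriction: if $\cA'$ has relative dimension at least $2$, one expects a general curve to have no torsion value. The results of \cite{BC20}, \cite{Dill} and \cite{Fer} do not need it.

The idea behind Theorem \ref{thm:height} is as follows. Say that $\cC$ is the image of a section $\sigma$ with $\sigma(s_0)=0$. The height of $s$ is a sum over all places of its proximity to $s_0$. Wherever $s$ is close to $s_0$, the point $\sigma(s)$ is close to the origin. Suppose that $\sigma(s)$ generates an abelian subvariety $B$ of large degree. Its canonical height is then very small once the polarization of $B$ is rescaled to have degree one. We prove an inequality of Lang-Silverman type which shows that so small a point cannot be so close to the origin. The argument takes place in $B$ itself, so it does not matter whether $B$ comes from the generic fiber.

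Exploiting the proximity to a fixed base point at all places is familiar from the $G$-function method. There, the base point is a degenerate fiber in the work of Andr\'e \cite{And} and Daw-Orr \cite{DO}, and an interior point in the recent work \cite{OAI3, OAI4} on curves in the Siegel threefold; see also Papas \cite{Pap}. Proximity to the origin is the generalized greatest common divisor of Silverman \cite{Sil05}, and the rescaling of the height goes back to Bertrand \cite{Ber}. Our determinant argument is a form of Bost's slope method \cite{Bost}. It uses an extremal abelian subvariety in the manner of Philippon-Waldschmidt \cite{PW} and Gaudron-R\'emond \cite{GRper}.

In Section \ref{sec:prelim}, we fix notation and make some reductions. In Section \ref{sec:inequality}, we prove the inequality just described, and in Section \ref{sec:galois} we deduce the height bounds from it. These two sections contain what is new. Sections \ref{sec:omin} and \ref{sec:transc} recall the results on point counting and functional transcendence that we need. In Section \ref{sec:proofs}, we finish by the strategy of Pila and Zannier \cite{PZ}, much as in \cite{BC20} and \cite{Dill}.

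\section{Preliminaries and Notation}\label{sec:prelim}

For a place $v$ of a number field $k$, the absolute value $|\cdot|_v$ extends the usual one on $\mathbb{Q}$. We put $n_v=[k_v:\mathbb{Q}_v]/[k:\mathbb{Q}]$. We set $\epsilon_v=1$ if $v$ is infinite and $\epsilon_v=0$ otherwise. Heights are absolute and logarithmic, and $h_F$ is the stable Faltings height.

Let $B$ be an abelian variety over $k$ with semistable reduction, and let $L$ be a symmetric ample line bundle on $B$, rigidified at the origin. We equip $L$ with its canonical metrics, for which the isomorphisms $[q]^\ast L\simeq L^{\otimes q^2}$ are isometries. For $x\in B(k)$ and non-zero $e\in L_x$, the canonical height is
\begin{equation}\label{eq:canonical}
\widehat h_L(x)=-\sum_v n_v\log\norm{e}_v.
\end{equation}
For an abelian subvariety $B'$ we write $\chi(B')=\dim H^0(B',L)$.

If $v$ is infinite, we give $\Lie B$ the norm of the Hermitian form of $L$. For a point $x$, we let $|x|_v$ be the smallest norm of a logarithm of $x$.

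If $v$ is finite, the norm on $\Lie B$ is defined by the Lie algebra of the N\'eron model. Parameters of the formal group of this model identify the kernel of reduction in $B(\bar k_v)$ with the open unit polydisc. For $x$ in this kernel, $|x|_v$ is the largest absolute value of a parameter at $x$. For all other $x$ we set $|x|_v=1$. We will use the following standard facts at a finite place $v\mid p$.
\begin{itemize}
\item Homomorphisms increase neither $|\cdot|_v$ nor the norm on the Lie algebra, since they extend to the N\'eron models.
\item For $r<1$, the ball $\{|x|_v\leq r\}$ is a subgroup. If $|m|_v=1$ or $r<|p|_v$, then multiplication by the integer $m\neq0$ maps it bijectively onto the ball of radius $|m|_vr$.
\end{itemize}
The \emph{proximity to the origin} of a non-zero point $x\in B(k)$ is
\[ \lambda_B(x)=\sum_vn_v\lambda_{B,v}(x),\qquad \lambda_{B,v}(x)=\log^+|x|_v^{-1}.\]

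If $\cA$ is isotrivial, then Theorem \ref{thm:main} follows from Theorem 1.1 of \cite{HP}. From now on we assume that it is not.

\begin{lem}\label{lem:reduction}
It suffices to prove Theorems \ref{thm:main} and \ref{thm:height} when $\cC$ is the image of a section $\sigma$ and the following hold, with all data defined over $K$.
\begin{enumerate}[label=(\roman*)]
\item We have $\cA=\cA'\times A_1\times A_2$ and $\sigma=(\sigma',\sigma_1,\gamma)$. Here the constant part of $\cA'_\xi$ is zero, $A_1$ and $A_2$ are abelian varieties over $K$, the differences of the values of $\sigma_1$ generate $A_1$, and $\gamma\in A_2(K)$.
\item The three factors are principally polarized and have full level $32$ structure.
\item There are a flat projective model of $\Sbar$ over the ring of integers of $K$ and a semiabelian scheme $\cG$ over it that extends $\cA'$.
\item There is a point $s_0\in\Sbar(K)$ at which $\sigma'$ extends to a section of $\cG$ with $\sigma'(s_0)=0$.
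\end{enumerate}
\end{lem}

\begin{proof}
The sets $\cA^{[j]}$ are respected by images and preimages under isogenies. Hypotheses and conclusions are therefore unaffected if we enlarge $K$, pass to a finite cover of $\cS$, or apply an isogeny. An isogeny of the generic fiber extends to an isogeny of abelian schemes over $\cS$.

Pulling back to the normalization of $\cC$ provides $\sigma$. Poincar\'e's reducibility theorem gives (i), and (ii) holds after further isogenies and a cover. Gabber's lemma (\cite{DelB}, Lemme 1.6) gives (iii) after another cover. Finally, (iv) holds once we replace $\sigma$ by a multiple, because $\cC$ has a torsion value.
\end{proof}

We keep this setting until the proofs of the two theorems are complete. For $s\in\cS$, the fiber $\cA_s$ has semistable reduction over $K(s)$. All its endomorphisms, and hence all its abelian subvarieties, are defined over $K(s)$ by \cite{Silb}. The pull-back of $\cG$ to the ring of integers of $K(s)$ is the identity component of the N\'eron model of $\cA'_s$ (\cite{BLR}, Section 7.4).

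On each factor we fix a symmetric line bundle that induces twice the principal polarization, and we use its third power to define canonical heights and norms on the fibers. We also fix a non-constant function $u\in K(\cS)$ whose only pole is $s_0$, of order $\mu$ say. For $s\neq s_0$ we put
\[ h(s)=\sum_vn_v\log^+|u(s)|_v,\qquad d(s)=[K(s):K].\]
Every Weil height on $\Sbar$ is bounded above by a linear function of $h$.

Outside Section \ref{sec:inequality}, the letter $c$ stands for positive constants that depend only on the data fixed so far and may change from line to line. We write $f_1\preceq f_2$ for $f_1\leq c\max\{1,f_2\}^c$.

\begin{lem}\label{lem:local}
There are real numbers $\gamma_v\geq0$, indexed by the places of $K$ and almost all zero, such that the following hold for all but finitely many $s\in\cS$. For a place $v$ of $K(s)$, put
\[ \ell_v=\frac1{2\mu}\log^+|u(s)|_v-\gamma_v,\]
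where $\gamma_v$ refers to the place of $K$ below $v$.
\begin{enumerate}[label=(\roman*)]
\item If $v$ is finite and $\ell_v>0$, then $|\sigma'(s)|_v\leq e^{-\ell_v}$.
\item If $v$ is infinite and $\ell_v>0$, then $|\sigma'(s)|_v\leq e^{-\ell_v}\min\{1,\rho_v\}$, where $\rho_v$ is the smallest norm of a non-zero period of $\cA'_s$ at $v$.
\item The $K(s)$-vector space $\Lie\cA'_s$ has a basis $(b_i)$ with
\[\sum_vn_v\log^+\max_i\norm{b_i}_v\leq c(1+h(s)).\]
\item The canonical height of $\sigma(s)$, $h_F(\cA_s)$ and $h_F(\cA'_s)$ are at most $c(1+h(s))$.
\end{enumerate}
\end{lem}

\begin{proof}
Above almost all finite places, the model of $\Sbar$ is smooth, $u$ is a morphism to $\mathbb{P}^1$ whose polar divisor is $\mu$ times the closure of $s_0$, and $\sigma'$ is a morphism to $\cG$ near this closure. If $|u(s)|_v>1$, then $s$ and $s_0$ agree modulo an element of absolute value $|u(s)|_v^{-1/\mu}$. So do $\sigma'(s)$ and the zero section, and (i) holds with $\gamma_v=0$.

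At any other finite place of $K$, choose an affine open subscheme of $\cG$ that contains the reduction of $\sigma'(s_0)$. Let $y_j$ be generators of its coordinate ring and let $x_i$ be generators of the ideal of the zero section. The rational functions $y_j\circ\sigma'$ are regular at $s_0$ with integral values, and the $x_i\circ\sigma'$ vanish there. If $|u(s)|_v$ is large, then $s$ lies in a small disc around $s_0$. Hence $|y_j(\sigma'(s))|_v\leq1$ and $|x_i(\sigma'(s))|_v\leq|u(s)|_v^{-1/(2\mu)}$. This gives (i) for large $\gamma_v$.

At an infinite place, fix a smooth metric on $\Lie\cG$ over the compact Riemann surface $\Sbar(\mathbb{C})$. By the norm estimates of \cite{Sch}, the ratio of this metric and the metric of the polarization is bounded in both directions by
\begin{equation}\label{eq:logsing}
c\bigl(1+\log^+\operatorname{dist}(s,\Sbar\setminus\cS)^{-1}\bigr)^c .
\end{equation}
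Near $s_0$ we have $\sigma'=\exp(w)$ for a holomorphic section $w$ of $\Lie\cG$ that vanishes at $s_0$. Moreover, the non-zero periods are bounded away from zero in the smooth metric. For large $|u(s)|_v$, it follows that $\norm{w(s)}_v\leq|u(s)|_v^{-3/(4\mu)}$ and $\rho_v\geq|u(s)|_v^{-1/(4\mu)}$. This gives (ii).

For (iii), specialize rational sections of $\Lie\cG$ that form a basis at the generic point. By \eqref{eq:logsing}, $\log^+\max_i\norm{b_i}_v$ is bounded by a local height function of a fixed effective divisor, which contains their poles and $\Sbar\setminus\cS$. Now sum over $v$.

Part (iv) is well known. See Theorem A of \cite{Sil83} for the canonical height and Section V.4 of \cite{FC} for the Faltings heights.
\end{proof}

\section{Height bounds for points near the origin}\label{sec:inequality}

In this section, $B$ is an abelian variety of dimension $n\geq1$ with semistable reduction over a number field $k$, and $L$ is the third power of a symmetric ample line bundle on $B$.

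\begin{prop}\label{prop:inequality}
Let $b_1,\dots,b_n$ be a $k$-basis of $\Lie B$ and put
\[ E_v=\max\{1,\norm{b_1}_v,\dots,\norm{b_n}_v\},\qquad M=\sum_vn_v\log E_v.\]
Let $\varepsilon>0$. If $y\in B(k)$ generates $B$, then
\[ \lambda_B(y)\leq\varepsilon M+c(n,\varepsilon)\left(1+\frac{\widehat h_L(y)}{\chi(B)^{1/n}}\right),\]
where $c(n,\varepsilon)$ depends only on $n$ and $\varepsilon$.
\end{prop}

The constant is independent of $k$ and $B$, which is essential for us. We prepare the proof with two lemmas and a zero estimate. Write $V_\delta=H^0(B,L^{\otimes\delta})$, and let $\norm{F}_{v,\sup}$ be the supremum of $\norm{F(x)}_v$ over $B(\bar k_v)$.

\begin{lem}\label{lem:smallbasis}
For infinitely many $\delta$, the space $V_\delta$ has a basis of sections $F$ with $\norm{F}_{v,\sup}\leq e^{\epsilon_v\delta}$ for all $v$.
\end{lem}

\begin{proof}
Choose sections $F_0,\dots,F_r$ of $L$ without a common zero. After multiplying them by a positive integer, we may assume that their norms are at most $C^{\epsilon_v}$ for some $C\geq1$. Choose an integer $q\geq1$ with $q^2>\log C$.

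The sections $[q]^\ast F_j\in V_{q^2}$ have the same norms and define a finite morphism to $\mathbb{P}^r$. So $\bigoplus_iV_{iq^2}$ is a finitely generated module over the algebra that they generate. We scale finitely many homogeneous generators to have norms at most $C_1^{\epsilon_v}$. Then $V_{iq^2}$ is spanned by sections of norm at most $(C_1C^i)^{\epsilon_v}$, and $C_1C^i\leq e^{iq^2}$ for large $i$.
\end{proof}

Suppose that $F\in V_\delta$ vanishes to order at least $i$ at $x\in B(k)$. We identify the tangent space at $x$ with $\Lie B$ by translation. The term of degree $i$ of $F$ at $x$ is then a well-defined homogeneous polynomial on $\Lie B$ with values in $L_x^{\otimes\delta}$. We write its value at $X_1b_1+\dots+X_nb_n$ as
\[\sum_{|\nu|=i}D_{x,\nu}(F)X^\nu.\]

\begin{lem}\label{lem:cauchy}
Let $F\in V_\delta\otimes\bar k_v$ satisfy $\norm{F}_{v,\sup}\leq1$ and vanish to order at least $i$ at $x\in B(k)$. Let $|\nu|=i$.
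\begin{enumerate}[label=(\roman*)]
\item We have $\norm{D_{x,\nu}(F)}_v\leq E_v^i\,(e^{\pi\delta}n^i)^{\epsilon_v}$.
\item Suppose also that $F$ vanishes to order at least $T_0\geq i$ at the origin, and that $x=jy$ with $y\in B(k)\setminus\{0\}$ and $1\leq j\leq J$. Then
\[\norm{D_{x,\nu}(F)}_v\leq e^{-(T_0-i)\lambda_{B,v}(y)}E_v^i\,\bigl(e^{\pi\delta}n^i(2J)^{T_0}\bigr)^{\epsilon_v}.\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $v$ be finite. Extend $L^{\otimes\delta}$ to a line bundle on the N\'eron model and choose a generator near the reduction of $x$. By N\'eron's description of local heights (\cite{Lang}, Chapter 11, Theorem 5.1), the canonical norm of this generator is a constant $\kappa$ on the residue class of $x$. This remains true for points over finite extensions of $k_v$: by semistability, the base change of the N\'eron model is open in the new N\'eron model.

On this residue class, $F$ is the product of the generator and a power series $f$ in the formal parameters, translated to $x$. We have $\kappa|f|_v\leq1$ on the open unit polydisc. Hence all coefficients of $f$ are bounded by $\kappa^{-1}$, and (i) follows.

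For (ii), we may assume that $r=|y|_v<1$. The expansion at the origin shows that $\norm{F}_v\leq r^{T_0}$ on the ball of radius $r$. This ball is a group that contains $x$. So the coefficients of degree $i$ in the expansion at $x$ are bounded by $\kappa^{-1}r^{T_0-i}$, as required.

Now let $v$ be infinite. There is an entire function $\theta_x$ on the complexified Lie algebra with
\[\norm{F(x+\exp z)}_v=|\theta_x(z)|\,e^{-\pi\delta\norm{z}_v^2/2}.\]
For $r>0$, Cauchy's inequality on the polydisc $|X_1|,\dots,|X_n|\leq r/(nE_v)$ gives
\begin{equation}\label{eq:cauchy}
\norm{D_{x,\nu}(F)}_v\leq(nE_v/r)^i\sup_{\norm{z}_v\leq r}|\theta_x(z)|.
\end{equation}
Taking $r=1$ proves (i).

For (ii), take $r=Je^{-\lambda_{B,v}(y)}$. If $r>\frac12$, then (ii) is weaker than (i). Otherwise $x$ has a logarithm of norm at most $r$. The Schwarz lemma for $\theta_0$ shows that $\norm{F(\exp z)}_v\leq e^{\pi\delta/2}(2r)^{T_0}$ for $\norm{z}_v\leq2r$. Therefore the supremum in \eqref{eq:cauchy} is at most $e^{\pi\delta}(2r)^{T_0}$, and (ii) follows.
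\end{proof}

The embedding of $B$ by $L$ is projectively normal and has addition laws of bidegree $(2,2)$ by \cite{LR}. Th\'eor\`eme 2.1 of \cite{Phi} thus takes the following form.

\begin{thm}[Philippon]\label{thm:zero}
Let $\Sigma\subset B$ be a finite set that contains the origin, and let $U\geq0$ be an integer. Suppose that a non-zero $F\in V_\delta$ vanishes to order at least $nU+1$ at every sum of $n$ elements of $\Sigma$. Then there is an abelian subvariety $B'$ of some codimension $a\geq1$ with
\[\binom{U+a}{a}\,\#\bigl((\Sigma+B')/B'\bigr)\,(n-a)!\,\chi(B')\,\delta^{n-a}\leq n!\,\chi(B)\,(2\delta)^n.\]
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:inequality}]
Put $\eta=\min\{\varepsilon/6,1/2\}$ and
\[ T=\max_{B'\neq B}\left(\frac{\chi(B)}{\chi(B')}\right)^{1/\codim B'},\]
where $B'$ runs over the proper abelian subvarieties. The maximum exists because the $\chi(B')$ are positive integers. Taking $B'=0$ shows that $T\geq\chi(B)^{1/n}\geq1$.

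Let $n_0$ be the smallest integer greater than $n!^2(6n/\eta^2)^n$, and put $J=nn_0$. Let $\delta$ be as in Lemma \ref{lem:smallbasis}. It will tend to infinity while everything else stays fixed. We set
\[ R=\dim V_\delta=\delta^n\chi(B),\quad T_0=\lfloor\eta\delta T\rfloor,\quad U=\left\lfloor\frac{\eta T_0}{2n}\right\rfloor,\quad T_1=nU+1.\]
For large $\delta$, we have $T_1\leq\eta T_0$ and $U\geq\eta^2\delta T/(3n)$.

\emph{Step 1: vanishing to order $T_0$ at the origin imposes $R_0\leq\eta R$ conditions on $V_\delta$.} Let $B'$ attain the maximum $T$ and let $a$ be its codimension. It is enough to count the conditions for vanishing to order $T_0$ along all of $B'$. The conormal bundle of $B'$ is trivial, so
\[ R_0\leq\binom{T_0-1+a}{a}\delta^{n-a}\chi(B')\leq\left(\frac{T_0}{\delta T}\right)^aR\leq\eta R.\]

\emph{Step 2: no non-zero $F\in V_\delta$ vanishes to order $T_1$ at all of $0,y,\dots,Jy$.} Otherwise we apply Theorem \ref{thm:zero} to $\Sigma=\{0,y,\dots,n_0y\}$. Since $y$ generates $B$, the elements of $\Sigma$ are distinct modulo the resulting $B'$. By the definition of $T$, we obtain
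\[ n_0\leq a!\,n!\,2^n\left(\frac{\delta T}{U}\right)^a\leq n!^2\left(\frac{6n}{\eta^2}\right)^n,\]
contrary to the choice of $n_0$.

\emph{Step 3: a non-zero determinant.} Consider the pairs $(0,i)$ with $0\leq i<T_0$ and the pairs $(j,i)$ with $1\leq j\leq J$ and $0\leq i<T_1$, in lexicographic order. Let $V^{j,i}\subset V_\delta$ consist of the sections that vanish to order greater than $i'$ at $j'y$ for all pairs $(j',i')<(j,i)$. This is a decreasing filtration. By Step 2, imposing the last condition leaves the zero space.

The linear forms $D_{jy,\nu}$ with $|\nu|=i$ are defined on $V^{j,i}$, and their common kernel is the next space of the filtration. Let $r_{j,i}$ be the dimension of the corresponding quotient, and choose $r_{j,i}$ of these forms that are linearly independent on it. Taken together, the chosen forms define an isomorphism
\[ \det V_\delta\simeq\bigotimes_{j,i}L_{jy}^{\otimes\delta r_{j,i}}.\]
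Let $\Delta\neq0$ be the image of $F_1\wedge\dots\wedge F_R$, where $F_1,\dots,F_R$ is the basis from Lemma \ref{lem:smallbasis}. The $r_{0,i}$ add up to $R_0$ and the other $r_{j,i}$ add up to $R_1=R-R_0$. Hence \eqref{eq:canonical} gives
\begin{equation}\label{eq:lower}
\sum_vn_v\log\norm{\Delta}_v\geq-R_1\delta J^2\,\widehat h_L(y).
\end{equation}

\emph{Step 4: upper bounds.} For each $v$, we change $F_1,\dots,F_R$ into a basis adapted to the filtration. This can be done by a matrix in $\GL_R$ of the valuation ring if $v$ is finite, and by a unitary matrix if $v$ is infinite. It does not change $\norm{\Delta}_v$, and the new sections have norm at most $(Re^\delta)^{\epsilon_v}$.

In the new basis, $\Delta$ is a product of determinants of sizes $r_{j,i}$. We estimate their entries by Lemma \ref{lem:cauchy}(i) if $j=0$ and by Lemma \ref{lem:cauchy}(ii) if $j\geq1$. Expanding the determinants costs a factor of at most $R^{R\epsilon_v}$. Summing over $v$, we find
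\begin{align*}
\sum_vn_v\log\norm{\Delta}_v\leq{}&R\bigl((\pi+1)\delta+2\log R\bigr)+(R_0T_0+R_1T_1)(M+\log n)\\
&+R_1T_0\log(2J)-R_1(T_0-T_1)\lambda_B(y).
\end{align*}

By Step 1, we have $R\leq2R_1$ and $R_0\leq2\eta R_1$. We compare with \eqref{eq:lower}, divide by $R_1T_0$ and let $\delta$ tend to infinity. The result is
\[(1-\eta)\lambda_B(y)\leq3\eta(M+\log n)+\log(2J)+\frac{J^2\,\widehat h_L(y)+2\pi+2}{\eta T}.\]
The proposition follows, since $J$ and $\eta$ depend only on $n$ and $\varepsilon$.
\end{proof}

\section{Galois orbit bounds}\label{sec:galois}

We return to the setting of Lemma \ref{lem:reduction}. We first bound the relations satisfied by $\sigma(s)$ in terms of $d(s)$ and $h(s)$, and then bound $h(s)$ in terms of $d(s)$.

For an endomorphism $f$ of a polarized abelian variety, let $f^\dagger$ be its image under the Rosati involution and let $\norm{f}^2$ be the largest eigenvalue of $f^\dagger f$. Then $\norm f$ is the operator norm of $f$ on the Lie algebra at every infinite place, and $\widehat h(f(x))\leq\norm f^2\,\widehat h(x)$ for all points $x$. We use the following known estimates.

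\begin{thm}\label{thm:known}
Let $A$ be a principally polarized abelian variety over a number field $k$. Suppose that all its endomorphisms are defined over $k$, and let $L$ be a symmetric ample line bundle on $A$. There is a constant $\kappa$, depending only on $\dim A$, such that the following hold with $Q=\bigl(2[k:\mathbb{Q}]\max\{1,h_F(A)\}\bigr)^\kappa$.
\begin{enumerate}[label=(\roman*)]
\item The space $\End(A)\otimes\mathbb{Q}$ has a basis of endomorphisms $f$ with $\norm f\leq Q$.
\item The group $A(k)$ has at most $Q$ torsion points, and its other points have $\widehat h_L\geq Q^{-1}$.
\item For every embedding $k\to\mathbb{C}$, a Siegel-reduced period matrix $\tau$ of $A$ has $\norm{\Im\tau}\leq Q$.
\end{enumerate}
\end{thm}

Part (i) is the endomorphism estimate of Masser and W\"ustholz \cite{MW}; see also Section 9 of \cite{GRpol}. Part (ii) goes back to Masser and David, and is proved in explicit form in \cite{GRsmall}. Part (iii) is Masser's matrix lemma \cite{Mas87}; see also \cite{GRper}.

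The next lemma is of the same kind as the bounds for relations in \cite{Mas88}.

\begin{lem}\label{lem:relation}
For all but finitely many $s\in\cS$, the following holds. Let $(A,x)$ be $(\cA_s,\sigma(s))$ or $(\cA'_s,\sigma'(s))$, and let $B$ be the identity component of the Zariski closure of $\mathbb{Z}x$. Then there is $\alpha\in\End(A)$ with
\[\alpha^\dagger=\alpha,\qquad\alpha(x)=0,\qquad(\ker\alpha)^0=B,\qquad\norm\alpha\preceq d(s)+h(s).\]
\end{lem}

\begin{proof}
Let $f_1,\dots,f_t$ be the basis from Theorem \ref{thm:known}(i), so $t\leq4g^2$. By Lemma \ref{lem:local}(iv) and Theorem \ref{thm:known}, there is an integer $q\geq1$ with $q\preceq d(s)+h(s)$ such that all $f_i(x)$ have height at most $q$, while all non-torsion points of $A(K(s))$ have height at least $q^{-1}$.

Say that $f_1(x),\dots,f_r(x)$ is a maximal $\mathbb{Z}$-linearly independent subfamily, and let $j>r$. Consider the $(X+1)^{r+1}$ combinations of $f_1(x),\dots,f_r(x),f_j(x)$ with coefficients in $\{0,\dots,X\}$. Modulo torsion, they lie in a ball of radius $(r+1)X\sqrt q$ in a Euclidean space of dimension $r$. Distinct ones are at distance at least $1/\sqrt q$, so there are at most $(1+2(r+1)Xq)^r$ of them. For $X=(3(r+1)q)^r$, two of the combinations therefore agree modulo torsion. This gives a relation with coefficients bounded by $X$ in which $f_j$ occurs.

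We multiply it by the number of torsion points of $A(K(s))$. In this way we get endomorphisms $\alpha_j$ with $\alpha_j(x)=0$ and $\norm{\alpha_j}\preceq d(s)+h(s)$ that span the annihilator of $x$ over $\mathbb{Q}$. By Poincar\'e's reducibility theorem, their common kernel has identity component $B$. We take $\alpha=\sum_j\alpha_j^\dagger\alpha_j$.
\end{proof}

\begin{prop}\label{prop:moving}
If $s\in\cS\setminus\{s_0\}$ and $\sigma'(s)$ does not generate $\cA'_s$, then $h(s)\leq c\log(2d(s))$.
\end{prop}

\begin{proof}
We may discard finitely many $s$. Write $A=\cA'_s$, $y=\sigma'(s)$ and $h=h(s)$. Let $B\neq A$ and $\alpha\neq0$ be as in Lemma \ref{lem:relation}. We give $B$ the restriction of the line bundle on $A$.

Let $P\in\mathbb{Z}[X]$ be the characteristic polynomial of $\alpha$ with all factors $X$ removed, with its sign chosen so that $m=P(0)>0$. Put $N=P(\alpha)$. Since $\alpha$ is symmetric, $N$ acts on $\Lie A$ at each infinite place as $m$ times the orthogonal projection onto $\Lie B$. In particular, we can regard $N$ as a surjective homomorphism $A\to B$. We have
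\begin{equation}\label{eq:m}
N(y)=my,\qquad m\preceq d(s)+h.
\end{equation}

We claim that for every place $v$ of $K(s)$,
\begin{equation}\label{eq:claim}
\ell_v>2\bigl|\log|m|_v\bigr|\quad\Longrightarrow\quad y\in B\ \text{ and }\ |y|_{B,v}\leq e^{-\ell_v+|\log|m|_v|}.
\end{equation}
The subscript $B$ indicates that the distance to the origin is measured in $B$.

Let $v$ be finite and put $r=e^{-\ell_v}/|m|_v$, so that $r<|m|_v$. On the balls of radius $r$ in $A$ and in $B$, multiplication by $m$ is then a bijection onto the balls of radius $e^{-\ell_v}$. By Lemma \ref{lem:local}(i), we have $|N(y)|_{B,v}\leq e^{-\ell_v}$. So there is $y_1\in B(\bar k_v)$, where $k=K(s)$, with $|y_1|_{B,v}\leq r$ and $my_1=N(y)=my$. Both $y$ and $y_1$ lie in the ball of radius $r$ in $A$, whence $y=y_1$.

Let $v$ be infinite. By Lemma \ref{lem:local}(ii), we have $y=\exp(w)$ with $\norm w_v\leq e^{-\ell_v}\min\{1,\rho_v\}$. By \eqref{eq:m}, the vector $mw-N(w)$ is a period. Its norm is at most $m\norm w_v<\rho_v$, so it is zero. Thus $w\in\Lie B$, and \eqref{eq:claim} is proved.

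We have $\sum_vn_v\bigl|\log|m|_v\bigr|=2\log m$, and therefore
\[\sum_vn_v\Bigl(\ell_v-2\bigl|\log|m|_v\bigr|\Bigr)\geq\frac h{2\mu}-c-4\log m.\]
If the right-hand side is not positive, then
\begin{equation}\label{eq:weak}
h\leq c(1+\log m).
\end{equation}
Suppose that it is positive. Then \eqref{eq:claim} applies at some place. So $y$ lies in $B$ and generates it.

For any fixed $\chi_0$, only finitely many $s$ have the property that $\sigma'(s)$ lies in a proper abelian subvariety with $\chi\leq\chi_0$. Indeed, such subvarieties have only finitely many Hilbert polynomials. The closed subgroups of fibers that have one of these Hilbert polynomials and contain the value of $\sigma'$ are parametrized by a scheme of finite type over $\cS$. Its image in $\cS$ misses the generic point, because $\sigma'$ is generating, and is therefore finite.

We may thus assume that $\chi(B)>\chi_0$, for a constant $\chi_0\geq1$ that we choose below. In particular $n=\dim B\geq1$ and $y\neq0$. By \eqref{eq:claim},
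\[\lambda_B(y)\geq\frac h{2\mu}-c-4\log m.\]

The images under $N$ of the vectors in Lemma \ref{lem:local}(iii) span $\Lie B$, and we select a basis among them. For this basis, the quantity $M$ of Proposition \ref{prop:inequality} is at most $c_1(1+h)+\log m$. By Lemma \ref{lem:local}(iv), we also have $\widehat h(y)\leq c_1(1+h)$. Here $c_1\geq1$ is independent of $s$ and $\chi_0$.

Put $\varepsilon=(8\mu c_1)^{-1}$. Then choose $\chi_0$ so large that $c(n,\varepsilon)\chi_0^{-1/n}\leq\varepsilon$ for $1\leq n\leq g$. Proposition \ref{prop:inequality} gives
\[\frac h{2\mu}-c-4\log m\leq\frac{1+h}{4\mu}+\log m+c.\]
So \eqref{eq:weak} holds in this case too. Together with \eqref{eq:m}, it gives $h\leq c\log(2d(s)+2h)$, and the proposition follows.
\end{proof}

It remains to treat the relations that link $\cA'_s$ with the constant part. For these, the positivity of the Hodge bundle is enough.

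\begin{prop}\label{prop:constant}
If $s\in\cS\setminus\{s_0\}$ and $\Hom(A_1\times A_2,\cA'_s)\neq0$, then $h(s)\leq c\log(2d(s))$.
\end{prop}

\begin{proof}
We may again discard finitely many $s$. Applying Theorem \ref{thm:known}(i) to $\cA_s$, we find a non-zero homomorphism $f:A_1\times A_2\to\cA'_s$ with $\norm f\preceq d(s)+h(s)$.

The local system of the $H^1(\cA'_s,\mathbb{C})$ on $\cS(\mathbb{C})$ is a direct sum $\mathbb{V}\oplus\mathbb{U}$ of variations of Hodge structure, where $\mathbb{U}$ is the maximal unitary subsystem and both summands are stable under complex conjugation. Correspondingly, the bundle $(\Lie\cG)^\vee$ on $\Sbar_{\mathbb{C}}$ is the direct sum of an ample bundle $\mathcal{E}$ and a unitary flat bundle, and $\mathbb{V}_s=\mathcal{E}_s\oplus\overline{\mathcal{E}_s}$. This is the decomposition of Fujita and Koll\'ar; see Proposition 4.10 of \cite{Kol} and the introduction of \cite{VZ}. The bundle $\mathcal{E}$ is the part of positive slope in the Harder-Narasimhan filtration, so it is defined over $K$.

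Suppose that all forms in $\mathcal{E}_s$ vanish on the image of $f$. A non-zero integral homology class of this image is then annihilated by $\mathbb{V}_s$. It lies in a unitary local system and in a lattice, so its monodromy orbit is finite. By the theorem of the fixed part (\cite{DelH}, 4.1.2 and 4.4.3), $\cA'_\xi$ has a non-zero constant part. This is a contradiction.

Hence some member of a fixed integral basis of $\Lie(A_1\times A_2)$ has an image $b$ under $f$ that is not annihilated by $\mathcal{E}_s$. Let $\norm\cdot_v'$ be the norm on $\Lie\cG$ given by the model at the finite places and by a smooth metric at the infinite ones. At the finite places $\norm b'_v\leq1$. By \eqref{eq:logsing} and the concavity of the logarithm,
\begin{equation}\label{eq:b}
\sum_vn_v\log\norm b_v'\leq\log\norm f+c\log(2+h(s)).
\end{equation}

Fix $a\geq1$ such that $\Sym^a\mathcal{E}\otimes\mathcal{O}(-\mu s_0)$ is generated by finitely many global sections. One of them, say $\omega$, satisfies $\omega(s)(b)\neq0$, where $\omega(s)$ is seen as a polynomial of degree $a$ on $\Lie\cA'_s$. Both $\omega$ and $u\omega$ are regular sections of $\Sym^a(\Lie\cG)^\vee$ on $\Sbar$. Therefore
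\[|\omega(s)(b)|_v\,\max\{1,|u(s)|_v\}\leq C_v\,(\norm b'_v)^a,\]
where $C_v$ depends only on the place of $K$ below $v$ and is $1$ for almost all of them. The product formula and \eqref{eq:b} now give $h(s)\leq c\log(2d(s)+2h(s))$. The proposition follows.
\end{proof}

\section{o-Minimality and definability}\label{sec:omin}

``Definable'' means definable in the o-minimal structure $\mathbb{R}_{\mathrm{an},\exp}$, and we identify $\mathbb{C}$ with $\mathbb{R}^2$. We need the following special case of Corollary 7.2 in \cite{HP}.

\begin{thm}[Habegger-Pila]\label{thm:counting}
Let $Z\subset\mathbb{R}^{m_1}\times\mathbb{R}^{m_2}$ be definable and let $\varepsilon>0$. There is a constant $c(Z,\varepsilon)$ with the following property. Let $H\geq1$. Suppose that more than $c(Z,\varepsilon)H^\varepsilon$ points $z$ satisfy $(w,z)\in Z$ for some $w\in\mathbb{Z}^{m_1}$ with entries bounded by $H$ in absolute value. Then there is a real analytic map $(0,1)\to Z$ whose first component is semialgebraic and whose second component is non-constant.
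\end{thm}

Put $\cA''=\cA'\times A_1$ and $\sigma''=(\sigma',\sigma_1)$, and let $g''$ be the relative dimension of $\cA''$. By Lemma \ref{lem:reduction}(ii), $\cA''$ is a pull-back of the universal family $\mathfrak{A}=\mathfrak{A}_{g'',16}$ of Section 2 of \cite{Dill}. The section $\sigma''$ gives a morphism $\cS\to\mathfrak{A}$. It is quasi-finite, because $\cA'$ is not isotrivial. Let $Y$ be the Zariski closure of its image.

Let $\exp:\mathbb{H}_{g''}\times\mathbb{C}^{g''}\to\mathfrak{A}(\mathbb{C})$ be the uniformization, where $\mathbb{H}_{g''}$ is the Siegel upper half space. Choose a finite union of translates of Siegel's fundamental domain that maps onto the base of $\mathfrak{A}$. Let $\mathcal{F}$ be the set of $(\tau,z)$ with $\tau$ in this union and $z\in\tau[0,1)^{g''}+[0,1)^{g''}$. By the theorem of Peterzil and Starchenko \cite{PS} (see Proposition 6.1 of \cite{Dill}), the restriction of $\exp$ to $\mathcal{F}$ is definable and surjective. Hence
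\[ X=\mathcal{F}\cap\exp^{-1}(Y(\mathbb{C}))\]
is definable.

\section{Functional transcendence}\label{sec:transc}

\begin{prop}\label{prop:transc}
On every analytic irreducible component of $\exp^{-1}(Y(\mathbb{C}))$, the coordinates $z_1,\dots,z_{g''}$ are algebraically independent over the field $\mathbb{C}(\tau)$ generated by the entries of $\tau$.
\end{prop}

\begin{proof}
Let $W$ be the smallest weakly special subvariety of $\mathfrak{A}$ that contains $Y$, and let $W_0$ be its image in the base. By Gao's Ax theorem of logarithmic type (\cite{Gao17}, Theorem 8.1), the field $\mathbb{C}(\tau,z)$ has transcendence degree $\dim W$ over $\mathbb{C}$. Since $W_0$ is weakly special, $\mathbb{C}(\tau)$ has transcendence degree at most $\dim W_0$. So it suffices to show that $\dim W=\dim W_0+g''$.

After a finite cover of $W_0$, the variety $W$ is a translate of an abelian subscheme by a torsion section and a constant section (\cite{Gao20}, Proposition 5.3; compare Theorem 7.1 of \cite{Dill}). If this subscheme were proper, a positive multiple of $\sigma''$ would become constant in a non-zero quotient $Q$ of $\cA''_\xi$. This point generates $Q$, so $Q$ equals its constant part. Then $\cA'_\xi$ maps to zero in $Q$. Thus $Q$ is a quotient of $A_1$ in which $\sigma_1$ is constant, which contradicts Lemma \ref{lem:reduction}(i).
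\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:height} and of the corollaries}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:height}}
Here $\cA=\cA'$, so the theorem follows from Lemma \ref{lem:reduction} and Proposition \ref{prop:moving}. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Let $\Sigma$ be the set of $s\in\cS\setminus\{s_0\}$ with $\sigma(s)\in\cA^{[2]}$. We assume that it is infinite and derive a contradiction.

\subsubsection{Bounding the height}
Suppose that neither Proposition \ref{prop:moving} nor Proposition \ref{prop:constant} applies to $s\in\Sigma$. Then every abelian subvariety of $\cA_s$ is the product of one in $\cA'_s$ and one in $A_1\times A_2$, and $\sigma'(s)$ generates $\cA'_s$. Hence $(\sigma_1(s),\gamma)$ lies in an algebraic subgroup of $A_1\times A_2$ of codimension at least $2$.

If $\sigma_1$ is constant, this is impossible, because $\sigma$ is generating. Otherwise, $(\sigma_1,\gamma)$ is a quasi-finite map to a curve that lies in no proper algebraic subgroup, and Theorem 1.1 of \cite{HP} leaves only finitely many such $s$. We conclude that
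\begin{equation}\label{eq:heightfinal}
h(s)\leq c\log(2d(s))\qquad\text{for all }s\in\Sigma.
\end{equation}
By Northcott's theorem, $d(s)$ is unbounded on $\Sigma$.

\subsubsection{Producing many integral points}
Take $s\in\Sigma$ with $d=d(s)$ large. Lemma \ref{lem:relation} and \eqref{eq:heightfinal} give $\alpha\in\End(\cA_s)$ with $\alpha(\sigma(s))=0$, $\dim\alpha(\cA_s)\geq2$ and $\norm\alpha\preceq d$. The induced surjection $A_2\to\alpha(\cA_s)/\alpha(\cA''_s)$ kills $\gamma$, and $\gamma$ generates $A_2$. So its target is zero, and
\begin{equation}\label{eq:rank}
\dim\alpha(\cA''_s)\geq2.
\end{equation}
The conjugates of $\alpha$ have the same properties at the $d$ conjugates of $s$ over $K$.

Fix a period matrix $\tau_2$ of $A_2$ and a logarithm $z_2$ of $\gamma$. For $(\tau,z)\in X$, put
\[\tilde\tau=\diag(\tau,\tau_2),\qquad\tilde z=\begin{pmatrix}z\\z_2\end{pmatrix},\qquad\Omega=\begin{pmatrix}\tilde\tau&E_g\end{pmatrix},\]
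where $E_g$ is the identity matrix. For $\Phi\in\M_{2g}(\mathbb{R})$, let $a(\Phi,\tau)$ be the matrix formed by the last $g$ columns of $\Omega\Phi$. If $\Phi$ is the rational representation of an endomorphism, then $a(\Phi,\tau)$ is its analytic representation.

Let $Z$ be the set of $(\Phi,\nu,\tau,z)\in\M_{2g}(\mathbb{R})\times\mathbb{R}^{2g}\times X$ such that
\begin{equation}\label{eq:linear}
a(\Phi,\tau)\,\tilde z=\Omega\nu
\end{equation}
and the first $g''$ columns of $a(\Phi,\tau)$ have rank at least $2$. This set is definable and does not depend on $s$.

For each conjugate of $s$, we choose $(\tau,z)\in X$ above its image in $\mathfrak{A}$. This gives at least $d/c$ distinct points. Write $\tilde z=\Omega x$, so that $x\in\mathbb{R}^{2g}$ is bounded. Let $\Phi\in\M_{2g}(\mathbb{Z})$ be the rational representation of the corresponding conjugate of $\alpha$. The vector $\nu=\Phi x$ is integral, because this endomorphism kills the value of $\sigma$. By \eqref{eq:rank}, we have $(\Phi,\nu,\tau,z)\in Z$.

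Consider the Gram matrix of the columns of $\Omega$ for the real part of the Hermitian form of the polarization. By Theorem \ref{thm:known}(iii) and \eqref{eq:heightfinal}, this matrix and its inverse have entries $\preceq d$. Since $\norm\alpha\preceq d$, the entries of $\Phi$ and $\nu$ are at most $d^\kappa$ in absolute value for large $d$, with $\kappa>0$ independent of $s$.

\subsubsection{Application of the point-counting theorem}
We apply Theorem \ref{thm:counting} with $\varepsilon=(2\kappa)^{-1}$, $H=d^\kappa$ and $d$ large. It yields a real analytic path in $Z$ along which $(\Phi,\nu)$ is semialgebraic and $(\tau,z)$ is non-constant.

After shrinking the interval, we may assume that $(\tau,z)$ stays in one smooth local branch of the analytic curve $\exp^{-1}(Y(\mathbb{C}))$. A polynomial in $(\tau,z)$ that vanishes along the path then vanishes on this branch, and so on an irreducible component. By Proposition \ref{prop:transc}, the entries of $z$, as functions on the interval, have transcendence degree $g''$ over $\mathbb{C}(\tau)$.

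On the other hand, $\mathbb{C}(\tau,\Phi,\nu)$ has transcendence degree at most $1$ over $\mathbb{C}(\tau)$, since $\Phi$ and $\nu$ are semialgebraic functions of one variable. Over this field, \eqref{eq:linear} is a system of linear equations for $z$ of rank at least $2$. So the transcendence degree of the entries of $z$ over $\mathbb{C}(\tau)$ is at most $1+(g''-2)<g''$. This contradiction proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:additive}}
The hypothesis passes to fibered powers. So it is enough to show that every section $\sigma$ of $\cA$ has a torsion value.

Let $\mathcal{N}$ be the N\'eron model over $\Sbar$ and suppose that $\mathcal{N}^0_{s_0}$ is unipotent. A positive multiple of $\sigma$ has its value at $s_0$ in $\mathcal{N}^0_{s_0}$. Pass to a finite cover over which $\cA$ has semistable reduction, and let $\mathcal{N}'$ be the N\'eron model there. The N\'eron mapping property gives a homomorphism from the base change of $\mathcal{N}$ to $\mathcal{N}'$. At a point above $s_0$, it maps the connected unipotent group $\mathcal{N}^0_{s_0}$ to a semiabelian variety, and so kills it. Our multiple of $\sigma$ therefore meets the zero section of $\mathcal{N}'$, and the same is true in every quotient. Theorem \ref{thm:main} now gives the first assertion.

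For the second, note that $(P_1,\dots,P_r)$ is a generating section of the $r$-th fibered power. A non-trivial relation over $\End(\cA_s)$ is a non-zero homomorphism $\cA_s^r\to\cA_s$ that kills its value. If $\cA_s$ contains no elliptic curve, the kernel has codimension at least $2$. \qed

\subsection{Proof of Corollary \ref{cor:orbit}}
Choose $\gamma_1,\dots,\gamma_r\in\Gamma$ that span $\Gamma\otimes\mathbb{Q}$. A positive multiple $\gamma$ of $(\gamma_1,\dots,\gamma_r)$ generates an abelian subvariety $A_3$ of $A_0^r$. The curve $\cC\times\{\gamma\}\subset\cA\times A_3$ has a torsion value, since the quotient by the constant part has not changed.

We check that this curve is generating. Let $x\in\cC_\xi$, and suppose that $f(x)+f'(\gamma)=0$ for homomorphisms $f$ and $f'$ from $\cA_\xi$ and $A_3$ to some abelian variety. As $\gamma$ generates $A_3$, the image of $f'$ lies in that of $f$. By Poincar\'e's reducibility theorem, $mf'=f\circ\psi$ for some integer $m\geq1$ and some homomorphism $\psi:A_3\to\cA_\xi$. Choose $\gamma'\in A_3$ with $m\gamma'=\gamma$. Then $x+\psi(\gamma')$ lies in the kernel of $mf$, and $\psi(\gamma')$ is constant. Our hypothesis forces $f=0$, and then $f'=0$.

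Finally, let $p\in\cC\cap(\Gamma_s+H)$. Then $mp-\phi(\gamma)\in H$ for some $m\geq1$ and some $\phi\in\Hom(A_3,\cA_s)$. So $(p,\gamma)$ lies in the preimage of $H$ under the surjective homomorphism $(m,-\phi):\cA_s\times A_3\to\cA_s$. This preimage has the same codimension as $H$, and the corollary follows from Theorem \ref{thm:main}. \qed

\end{document}
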